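\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\prim}{\mathcal{P}}
\newcommand{\comp}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MSF}{\mathrm{F}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title[Coalescence of Prim's algorithm]{Coalescence of Prim's algorithm and the critical dimension of the long-range minimal spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether Prim's algorithm on an infinite weighted graph forgets its root, or equivalently whether the minimal spanning forest is a single tree. The answer is predicted to change at dimension six. Disconnection in high dimensions was proved recently, while the known proofs of connectivity rely on planar geometry.

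We give each pair $x,y\in\Z^d$ an exponential weight whose rate decays like $|x-y|^{-d-\alpha}$, so that dimension six corresponds to $d=3\alpha$. We prove that the forest is {\em a single tree} when $d/3\leq\alpha<1$, and also at the threshold $\alpha=d/3$ in every dimension $d\leq5$. It has {\em infinitely many trees} when $\alpha<d/3$. The main step is to confine the algorithm in space at the scale of a critical percolation cluster of the same volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and novelty}

Prim's algorithm~\cite{Prim} grows a tree from a root by repeatedly adding the lightest edge that leaves it. On a finite graph it ends with the minimal spanning tree, whatever the root. On an infinite graph it only finds the invasion percolation cluster of the root, and the union of these clusters over all roots is the minimal spanning forest (MSF). Corsini, G\"undlach and van der Hofstad~\cite{CGH} showed that, seen from the root of a large finite graph, the algorithm evolves from the invasion percolation cluster to the tree of the MSF that contains the root.

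Does this final tree contain every vertex? The question goes back to Newman and Stein~\cite{NS94,NS96}, and for $\Z^d$ it is Question~6.8 of Lyons, Peres and Schramm~\cite{LPS}. Jackson and Read~\cite{JR} predicted that the answer changes at dimension six. Bai, Gu and Peres~\cite{BGP} recently proved disconnection in high dimensions. On the other side of the threshold, connectivity was known for planar lattices and slabs, where every infinite path has to cross large critical circuits.
\smallskip

Here we prove the {\em low-dimensional} side of the prediction, including the threshold itself, for weights with a power-law kernel. To our knowledge, this is the first proof of connectivity for a lattice model with a continuous phase transition that makes no use of planar geometry. It gives the first such examples on $\Z^3$, $\Z^4$ and $\Z^5$, and the first family of lattice models in which the transition from one tree to infinitely many is located exactly. The nearest-neighbour question in dimensions $3\leq d\leq 6$ remains open.

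\subsection{Main result}

Fix $d\geq1$ and $\alpha>0$, and write $|\cdot|$ for the Euclidean norm. We give every pair $\{x,y\}$ of distinct points of $\Z^d$ an independent exponential weight of rate $J(|x-y|)$, where $J$ is as follows:

\begin{assumption}[Power-law kernel]\label{ass:kernel}
The function $J\colon[1,\infty)\to(0,\infty)$ is continuously differentiable with $J'<0$, and $J(\ell)=c_J\ell^{-d-\alpha}$ for some $c_J>0$ and all large $\ell$.
\end{assumption}

The pairs of weight at most $\beta$ form long-range percolation at parameter $\beta$, which is a locally finite graph. For $\alpha<2$ the effective dimension of this model is $2d/\alpha$, and this equals six when $d=3\alpha$.

Let $\prim_n(x)$ be the tree with $n$ vertices grown by Prim's algorithm from $x$, and let $\prim_\infty(x)$ be the union of these trees. The (wired) MSF is $\MSF=\bigcup_x\prim_\infty(x)$. We write $x\sim y$ when $x$ and $y$ lie in the same tree of $\MSF$. This holds if and only if $\prim_\infty(x)$ and $\prim_\infty(y)$ share a vertex, and in that case they differ by finitely many vertices. See~\cite[Propositions~3.3 and~3.4]{LPS}, whose proofs only need the edges below each given weight to form a locally finite graph.

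\begin{theorem}[Number of trees in the minimal spanning forest]\label{thm:main}
Let Assumption~\ref{ass:kernel} hold.
\begin{itemize}
\item[(a)] If $d/3\leq\alpha<1$, or if $\alpha=d/3$ and $d\leq5$, then $\MSF$ is almost surely a single tree. Thus any two runs of Prim's algorithm visit the same vertices, with finitely many exceptions.
\item[(b)] If $\alpha<d/3$, then $\prob(0\sim z)\to0$ as $|z|\to\infty$, and $\MSF$ almost surely has infinitely many trees.
\end{itemize}
In particular, for $\alpha<1$ the forest is connected if and only if $d\leq3\alpha$.
\end{theorem}

We prove part (a) in three steps. First, we show that the weights chosen by the algorithm stay in the critical window as long as the algorithm stays confined in space. Second, we show the converse, and an induction over scales gives both properties. The outcome is that half of the first $n$ vertices lie within distance of order $r(n)$ from the root, where $r(n)$ is the length scale of a critical cluster of volume $n$. Third, two such sets are joined by a light edge with probability of order $n^2r(n)^{-d-\alpha}$. This is of order $1$ when $d<3\alpha$ and of order $1/\log n$ when $d=3\alpha$. Its sum over geometric scales diverges in both cases, which forces the two runs to meet.
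\smallskip

\paragraph{\bf Organisation} Section~\ref{sec:background} contains the percolation estimates. Section~\ref{sec:prim} applies them to Prim's algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:examples} gives examples and describes the cases left open. Appendix~\ref{app:symbols} collects the notation.

\subsection{Related literature}

\paragraph{\bf Connectivity of the minimal spanning forest}
Aldous and Steele~\cite{AS} identified the MSF as the local limit of minimal spanning trees. Its connectivity on $\Z^2$ is due to Chayes, Chayes and Newman~\cite{CCN} and to Alexander and Molchanov~\cite{AM}. Newman, Tassion and Wu~\cite{NTW} extended it to slabs. For the uniform spanning forest, Pemantle~\cite{Pem} proved that connectivity holds exactly when $d\leq4$.
\medskip

\paragraph{\bf High dimensions}
Newman and Stein~\cite{NS94,NS96} related the number of trees to the ground states of a highly disordered spin glass, and suggested a threshold at dimension eight. Jackson and Read~\cite{JR} argued for six. Bai, Gu and Peres~\cite{BGP} proved that there are infinitely many trees on the nearest-neighbour lattice for $d\geq11$, and on sufficiently spread-out lattices of finite range for $d\geq7$. Theorem~\ref{thm:main}(b) is the long-range counterpart of their result, and we include it to show that part (a) is sharp.
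\medskip

\paragraph{\bf Critical long-range percolation}
Our one substantial input is Hutchcroft's determination of critical cluster volumes~\cite{H1,H2,H3}, stated as Theorem~\ref{thm:input} below. We also use his way of cutting off the kernel and of differentiating in the cut-off. These results are at the critical point, whereas Prim's algorithm keeps choosing supercritical weights. Most of Section~\ref{sec:background} is devoted to passing above the critical point.
\medskip

\paragraph{\bf Origin of the other tools}
Comparing invasion with supercritical clusters goes back to~\cite{CCN}, and is also the mechanism in~\cite{CGH}. Joining two large sets by a long edge is the basis of the renormalisation arguments in~\cite{NSch,Berger}. Covering an invasion by clusters that are revealed on entry also appears in~\cite{BGP}. The last step of Lemma~\ref{lem:conc} is the argument of Janson~\cite{Janson}, in the form used for bounded size-bias couplings~\cite{GG}.

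\subsection{Discussion of the results}

\paragraph{\bf The critical dimension}
For $\alpha<2$, effective dimension eight corresponds to $d=4\alpha$. Theorem~\ref{thm:main} therefore confirms the value six from both sides in this family. It also shows that the threshold belongs to the connected phase, as it does for the uniform spanning forest. At the threshold the relevant series diverges only like $\sum1/k$, so the proof cannot afford to lose any power of $\log n$.
\medskip

\paragraph{\bf Locally finite graphs with uniform weights}
Fix a supercritical $b$ and keep only the edges of weight at most $b$ in the Poisson construction of Section~\ref{sec:notation}. This gives a locally finite random multigraph with i.i.d.\ uniform weights. Started in its infinite cluster, Prim's algorithm never uses a heavier edge. In case (a), the tree of the root in the MSF therefore spans the whole infinite cluster. This tree is the end point of the limiting process considered in~\cite{CGH}.

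\section{Background work and preliminary results}\label{sec:background}

From now on $(d,\alpha)$ is one of the pairs in Theorem~\ref{thm:main}. The positive constants $c$ and $C$ may change from line to line, and depend only on $d$ and $J$ unless stated otherwise.

\subsection{Graph notations}\label{sec:notation}

We construct the weights from a Poisson process whose points we call {\em edges}. An edge $e$ consists of a pair $\{x,y\}$, a {\em weight} $w>0$ and a {\em range} $\ell=\ell(e)>|x-y|$. For each pair the intensity is $dw\,|J'(\ell)|\,d\ell$. The lightest edge between $x$ and $y$ then has the required law, and Prim's algorithm ignores the others.

For $\rho\geq1$, an edge is {\em $\rho$-short} if its range is at most $\rho$, and {\em $\rho$-long} otherwise. Per unit of weight, the rates of $\rho$-long edges between $x$ and $y$, and at a given vertex, are
\begin{equation}\label{eq:rates}
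J(\rho\vee|x-y|)\leq C\rho^{-d-\alpha}
\qquad\text{and}\qquad
\varphi(\rho)=\sum_{y\neq0}J(\rho\vee|y|)\asymp\rho^{-\alpha}.
\end{equation}
If $0<|x-y|\leq\rho$, the edges between $x$ and $y$ with range in $(\rho,2\rho]$ have rate
\begin{equation}\label{eq:ratelow}
J(\rho)-J(2\rho)\geq c\rho^{-d-\alpha}.
\end{equation}

Let $\omega(\beta,\rho)$ be the graph of $\rho$-short edges of weight at most $\beta$, and let $\comp_x=\comp_x(\beta,\rho)$ be the cluster of $x$ in it. For $t>0$, set
\[
\pi_{\beta,\rho}(t)=\prob(|\comp_0|\geq t),\qquad
\psi_{\beta,\rho}(t)=\frac{\expec[|\comp_0|\wedge t]}{t}=\frac1t\int_0^t\pi_{\beta,\rho}(s)\,ds.
\]
Note that $\psi(t)$ is non-increasing and $t\psi(t)$ is non-decreasing. We also write $\tau_{\beta,\rho}(x)=\prob(x\in\comp_0)$, $\chi^{(p)}_{\beta,\rho}=\expec|\comp_0|^p$ and $\chi=\chi^{(1)}$. We omit $\rho$ when $\rho=\infty$. The map $\beta\mapsto\pi_\beta(t)$ is continuous, since the event is decided by the edges at fewer than $t$ explored vertices. The critical value $\beta_c$ of $\omega(\beta)$ lies in $(0,\infty)$; for $d=1$ see~\cite{NSch}. Let $B_R=\{x\in\Z^d\colon|x|\leq R\}$.

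For Prim's algorithm from $0$ we write $\prim_n=\prim_n(0)$. Its vertices are $v_1=0,v_2,\ldots$ in order, and $w_s$ is the weight of the edge that adds $v_{s+1}$. By the definition of the algorithm,
\begin{equation}\label{eq:basic}
\text{if $\prim_s$ meets a cluster of $\omega(\beta)$ with more than $s$ vertices, then }w_s\leq\beta.
\end{equation}
In particular $\sup_sw_s<\infty$ almost surely, because some edge joins $0$ to an infinite cluster of $\omega(2\beta_c)$.

Let $\cG_s$ be generated by all the edges that touch $v_1,\ldots,v_s$. Then $\prim_{s+1}$ is $\cG_s$-measurable. Given $\cG_s$, the edges with both ends outside $\prim_s$ have their original law.

\subsection{Critical clusters}

For $t\geq1$, define
\[
U(t)=\begin{cases}
t^{-(d-\alpha)/(d+\alpha)}&\text{if }d<3\alpha,\\
t^{-1/2}(\log et)^{1/4}&\text{if }d=3\alpha,\\
t^{-1/2}&\text{if }d>3\alpha,
\end{cases}
\qquad\qquad r(t)=\big(tU(t)\big)^{1/\alpha}.
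\]
Let $a$ equal $(d-\alpha)/(d+\alpha)$, $1/4$ and $1/2$ in the three cases. Then $0<a\leq1/2$ and
\begin{equation}\label{eq:regular}
(t/s)^a\leq U(s)/U(t)\leq(t/s)^{1/2}\qquad\text{for }1\leq s\leq t.
\end{equation}
Moreover,
\begin{equation}\label{eq:q}
q(t):=\frac{t^2}{r(t)^{d+\alpha}}=\frac{t}{U(t)r(t)^d}\leq1,
\end{equation}
with $q(t)=1$ if $d<3\alpha$ and $q(t)=1/\log(et)$ if $d=3\alpha$.

The law of $\omega(\beta,\rho)$ is the cut-off measure of~\cite{H1,H2,H3}, up to a normalisation of the norm, and Assumption~\ref{ass:kernel} implies the hypothesis on the kernel made there. The cases $d>3\alpha$, $d<3\alpha$ and $d=3\alpha$ of the next theorem come from~\cite{H1}, from~\cite{H2}, and from~\cite{H3} together with~\cite{H1}, respectively:

\begin{theorem}[Hutchcroft]\label{thm:input}
Suppose that $d>3\alpha$, or $d<3\alpha<3$, or $d=3\alpha<6$. Then $\pi_{\beta_c}(t)\asymp U(t)$ for $t\geq1$. If moreover $d\geq3\alpha$, then $\chi_{\beta_c,\rho}\asymp\rho^\alpha$ for $\rho\geq1$. If $d=3\alpha<6$, then $\chi^{(2)}_{\beta_c,\rho}\leq C\rho^{3\alpha}(\log e\rho)^{-1/2}$ for $\rho\geq1$.
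\end{theorem}

We use the Harris and BK inequalities~\cite{Grimmett} and the mass-transport principle on $\Z^d$ freely. We also need the tree-graph inequalities~\cite{AN} and the mean-field lower bound~\cite{DCT}:
\begin{equation}\label{eq:classical}
\chi^{(p)}\leq(2p-3)!!\,\chi^{2p-1},\qquad\qquad
\prob(|\comp_0(\beta)|=\infty)\geq\frac{\beta-\beta_c}{\beta}\quad(\beta\geq\beta_c).
\end{equation}

Finally, let $\rho<\infty$ and increase either $\beta$ or $\rho$. Let $g(y)$ be the rate at which edges between $0$ and $y$ are added, and let $G=\sum_yg(y)$. As in~\cite{AN}, $1/\chi$ is continuous, with $1/\infty=0$. Where $\chi<\infty$, Russo's formula and translation invariance give, off a discrete set of parameters,
\[
\chi'=\sum_yg(y)\expec\big[|\comp_0||\comp_y|;y\notin\comp_0\big],\qquad
(\chi^{(2)})'=3\sum_yg(y)\expec\big[|\comp_0|^2|\comp_y|;y\notin\comp_0\big].
\]
Conditioning on $\comp_0$ bounds these from above, and the Harris inequality bounds the first from below:
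\begin{equation}\label{eq:diff}
G\chi^2-\|g\|_\infty\chi^{(3)}\leq\chi'\leq G\chi^2,\qquad\qquad(\chi^{(2)})'\leq3G\chi\chi^{(2)}.
\end{equation}

\begin{lemma}[Removing the long edges]\label{lem:cutoff}
\hfill
\begin{itemize}
\item[(i)] For all $\beta,\rho,t$, we have $\psi_\beta(t)\leq\psi_{\beta,\rho}(s)$, where $t/s=1+\beta\varphi(\rho)t\psi_\beta(t)$.
\item[(ii)] Suppose that $\pi_{\beta,\rho}(s)\leq C_1U(s)$ for $1\leq s\leq t$ and that $\psi_{\beta,\rho}(t)\geq c_1U(t)$. Then $\pi_{\beta,\rho}(\varepsilon t)\geq c_1U(t)/2$ for some $\varepsilon\in(0,1)$ that depends only on $c_1$ and $C_1$.
\item[(iii)] If $m\geq1$ and $\rho\geq Cr(m)$, then $\pi_{\beta_c,\rho}(m)\geq cU(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Condition on $\comp=\comp_0(\beta,\rho)$, which we may assume finite. Every other vertex of $\comp_0(\beta)$ is connected, off $\comp$, to the outer end of a $\rho$-long edge of weight at most $\beta$ leaving $\comp$. The sizes of these clusters, each truncated at $t$, have total conditional mean at most $|\comp|\beta\varphi(\rho)t\psi_\beta(t)$. By Jensen's inequality, $t\psi_\beta(t)\leq\expec[(|\comp|t/s)\wedge t]=t\psi_{\beta,\rho}(s)$.

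(ii) We may take $C_1\geq1$. By~\eqref{eq:regular}, $\pi_{\beta,\rho}(s)\leq C_1U(t)(t/s)^{1/2}$ for $0<s\leq t$. Hence $\psi_{\beta,\rho}(t)\leq2C_1\sqrt\varepsilon\,U(t)+\pi_{\beta,\rho}(\varepsilon t)$, and we take $\varepsilon$ small.

(iii) Theorem~\ref{thm:input} and~\eqref{eq:regular} give $\psi_{\beta_c}\asymp U$. For $\rho\geq r(t)$, part (i) then gives $\psi_{\beta_c,\rho}(t/C)\geq cU(t)$, and so $\psi_{\beta_c,\rho}(t)\geq cU(t)$. Now apply (ii) and take $t=m/\varepsilon$.
\end{proof}

\subsection{Large clusters above the critical point}

We first show that the vertices in large clusters are evenly spread. The bound needs no information on the diameter of the clusters, and it holds even when infinite clusters exist:

\begin{lemma}[Concentration of large clusters]\label{lem:conc}
Let $B\subset\Z^d$ be finite, $m\geq1$ and $X=|\{y\in B\colon|\comp_y(\beta,\rho)|\geq m\}|$. Then, for all $\beta$ and $\rho$,
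\[
\prob\big(X\leq\expec X/2\big)\leq\exp\Big(-\frac{\expec X}{96m}\Big).
\]
\end{lemma}

\begin{proof}
Replacing $m$ by $\lceil m\rceil\leq2m$, it suffices to prove the bound with $48$ in place of $96$ for integer $m$. We identify parallel edges. Let $A_y=\{|\comp_y|\geq m\}$. On $A_y$ we construct a witness for $A_y$ whose removal decreases $X$ by at most $3m$.

Take a spanning tree $T$ of $\comp_y$, rooted at $y$. Call a vertex {\em large} if it has at least $m$ descendants, itself included, and {\em small} otherwise. Start from $W=\{y\}$ with current vertex $y$, and repeat the following step while $|W|<m$. If the current vertex has a small child outside $W$, add that child and all its descendants to $W$. Otherwise add a large child and make it the current vertex. Such a child exists, as otherwise $W$ would contain all descendants of a large vertex.

We end with a subtree $W$ such that $m\leq|W|\leq2m$. Delete its edges from $T$. Each remaining component contains exactly one vertex of $W$. The component of a small vertex of $W$ is a singleton. The component of a former current vertex is either a singleton or contains a large child with all its descendants. Only the component of the last current vertex remains. So at most $3m$ vertices lie in components of size less than $m$.

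It follows that $A_y\cap\{X\geq k\}$ implies the disjoint occurrence of $A_y$ and $\{X\geq k-3m\}$. By the BK inequality, the law of $X$ given $A_y$ is stochastically dominated by that of $X+3m$. Put $f(\lambda)=\expec e^{-\lambda X}$. For $0\leq\lambda\leq1/(12m)$,
\[
-f'(\lambda)=\sum_{y\in B}\expec\big[e^{-\lambda X};A_y\big]\geq e^{-3\lambda m}f(\lambda)\,\expec X\geq\tfrac34f(\lambda)\,\expec X.
\]
Thus $f(\lambda)\leq e^{-3\lambda\expec X/4}$, and Markov's inequality with $\lambda=1/(12m)$ finishes the proof.
\end{proof}

An evenly spread set is hard to avoid, because of the long edges:

\begin{lemma}[Hitting the large clusters]\label{lem:hit}
There is a constant $D$ with the following property. Let $\beta_c\leq\beta'\leq\beta$, $2\leq2\rho\leq\rho'\leq\infty$ and $m,s\geq1$. Set $H=\{y\colon|\comp_y(\beta',\rho)|\geq m\}$ and $p=\pi_{\beta',\rho}(m)$. If $p\rho^d\geq Dm$ and $sp\geq D\rho^\alpha$, then
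\[
\pi_{\beta,\rho'}(s)\leq2\,\prob\big(\comp_0(\beta,\rho')\text{ is infinite or meets }H\big).
\]
\end{lemma}

\begin{proof}
Write $\comp=\comp_0(\beta,\rho')$ and $\pi=\pi_{\beta,\rho'}(s)$. Call $x$ {\em bad} if $|H\cap(x+B_\rho)|\leq p|B_\rho|/2$, and {\em good} otherwise. Being bad is a decreasing event, of probability at most $e^{-cD}$ by Lemma~\ref{lem:conc}. By mass transport and the Harris inequality,
\[
\prob\big(s\leq|\comp|<\infty,\text{ at least half of $\comp$ is bad}\big)\leq2\,\prob\big(0\text{ is bad},\,|\comp|\geq s\big)\leq2e^{-cD}\pi.
\]

Next, reveal $H$ and all edges except those that touch $H$ and have range in $(\rho,2\rho]$. This determines the cluster $\comp^\circ$ of $0$ in $\omega(\beta,\rho')$ with $H$ deleted. If $\comp$ avoids $H$, then $\comp=\comp^\circ$ and no unrevealed edge of weight at most $\beta$ joins $\comp^\circ$ to $H$. When $\comp^\circ$ has at least $s/2$ good vertices, \eqref{eq:ratelow} bounds the conditional probability of this by $\exp(-csp\rho^{-\alpha})\leq e^{-cD}$. Since $\prob(|\comp^\circ|\geq s)\leq\pi$, we get
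\[
\prob\big(s\leq|\comp|<\infty,\,\comp\cap H=\varnothing\big)\leq3e^{-cD}\pi,
\]
which is at most $\pi/2$ for large $D$.
\end{proof}

The next result says that once the volume tail exceeds its critical order, it decays much more slowly than $U$ from then on:

\begin{proposition}[Persistence of large clusters]\label{prop:persist}
There is a constant $C_0$ such that, for all $\beta\geq\beta_c$, $1\leq s\leq t$ and $C_0r(t)\leq\rho\leq\infty$,
\[
\psi_{\beta,\rho}(s)\leq C_0(t/s)^{a/2}\pi_{\beta,\rho}(t)+C_0U(s).
\]
\end{proposition}

\begin{proof}
Write $\pi=\pi_{\beta,\rho}$, $\comp=\comp_0(\beta,\rho)$ and $\Lambda=4^{1/a}$. We first show that
\begin{equation}\label{eq:onestep}
\pi(s)\leq2\pi(\Lambda s)+CU(s)\qquad\text{for }1\leq s\leq t.
\end{equation}
Choose a large constant $D_1$, and then a large constant $D_2$. The bound is trivial for $s<D_2$. Otherwise put $m=s/D_2$, $\rho_0=D_1r(m)$ and $H=\{y\colon|\comp_y(\beta_c,\rho_0)|\geq m\}$. The density of $H$ is $p\asymp U(m)$, by Lemma~\ref{lem:cutoff}(iii). By~\eqref{eq:q},
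\[
p\rho_0^d/m\geq cD_1^d\geq D,\qquad sp\rho_0^{-\alpha}\geq cD_2D_1^{-\alpha}\geq D.
\]
If $C_0\geq2D_1$, Lemma~\ref{lem:hit} gives $\pi(s)\leq2\pi(\Lambda s)+2\prob(|\comp|<\Lambda s,\,\comp\cap H\neq\varnothing)$. A cluster that meets $H$ contains at least $m$ vertices of $H$. So, by mass transport,
\[
\frac{m}{\Lambda s}\,\prob\big(|\comp|<\Lambda s,\,\comp\cap H\neq\varnothing\big)\leq\expec\Big[\frac{|\comp\cap H|}{|\comp|};|\comp|<\infty\Big]\leq p\leq CU(s).
\]
This proves~\eqref{eq:onestep}.

Iterate~\eqref{eq:onestep} up to the first $k$ with $\Lambda^ks\geq t$. We have $2^k\leq2(t/s)^{a/2}$, and $2^iU(\Lambda^is)\leq2^{-i}U(s)$ by~\eqref{eq:regular}. Hence $\pi(s)\leq2(t/s)^{a/2}\pi(t)+CU(s)$. Inserting this in $s\psi_{\beta,\rho}(s)=1+\int_1^s\pi$ and using~\eqref{eq:regular} gives the claim.
\end{proof}

We say that $\beta\geq\beta_c$ is {\em critical up to volume $m$} if $\pi_\beta(s)\leq2C_0U(s)$ for $1\leq s\leq m$. Since $\pi\leq\psi$, Proposition~\ref{prop:persist} and~\eqref{eq:regular} have the following consequence:

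\begin{corollary}[The critical window]\label{cor:window}
Let $\beta\geq\beta_c$ and $K,t\geq1$. If $\pi_\beta(t)\leq KU(t)$, then $\psi_\beta(t)\leq CKU(t)$, and $\beta$ is critical up to volume $tK^{-2/a}$.
\end{corollary}

\subsection{Correlation length at the critical dimension}

The next result is only needed for $d=3,4,5$. There $\alpha\geq1$, and bounding a displacement by the sum of the edge lengths is too crude.

\begin{proposition}[Size and extent of cut-off clusters]\label{prop:length}
Let $d=3\alpha<6$. There is $c_0\in(0,1)$ such that, if $\beta$ is critical up to volume $m\geq1$ and $1\leq\rho\leq c_0r(m)$, then
\[
\sum_x\big(1+|x|/\rho\big)\tau_{\beta,\rho}(x)\leq C\rho^\alpha.
\]
\end{proposition}

\begin{proof}
We drop $\beta$ from the notation, and put $r=r(m)$ and $V_\rho=\chi^{(2)}_\rho/\chi_\rho^3$. Let $\Lambda$ be a large constant. By taking $c_0$ small, we may assume that $r$ is large in terms of $\Lambda$. By~\eqref{eq:classical}, we then have $\beta\leq2\beta_c$ and
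\[
\beta-\beta_c\leq CU(m)\leq Cr^{-\alpha}\sqrt{\log r}.
\]
Let $\rho_*$ be the first $\rho\in[1,r]$ with $\chi_\rho=\Lambda\rho^\alpha$, and let $\rho_*=r$ if there is none. In the first two steps, $c$ and $C$ do not depend on $\Lambda$.
\smallskip

{\em Step 1: $V_\rho\leq C(\log e\rho)^{-1/2}$ for $\rho\leq\rho_*$.}
Let $\rho_1=r(\log r)^{-1/\alpha}$. For $\rho\leq\rho_1\wedge\rho_*$ we have $(\beta-\beta_c)\chi_\rho\leq1$. Integrating~\eqref{eq:diff} in $\beta$ shows that $\chi_\rho$ and $\chi^{(2)}_\rho$ are within a constant factor of their values at $\beta_c$. By Theorem~\ref{thm:input}, the claim holds for these $\rho$, and $\rho_*>\rho_1$ if $\Lambda$ is large.

Now apply~\eqref{eq:diff} in $\rho$. Here $g(y)=\beta|J'(\rho)|\ind_{\{0<|y|<\rho\}}$, so $G=-\beta\varphi'(\rho)\leq C\rho^{-\alpha-1}$ and $\|g\|_\infty\leq C\rho^{-d}G$. By Cauchy--Schwarz and~\eqref{eq:classical}, $\chi^{(3)}\leq\sqrt{15V}\chi^5$. Since $d=3\alpha$, for $1<\rho\leq\rho_*$ we obtain
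\begin{equation}\label{eq:flow}
\chi_\rho'\geq\big(1-C\Lambda^3\sqrt{V_\rho}\big)G\chi_\rho^2,
\qquad\text{and hence}\qquad
(\log V_\rho)'\leq C\Lambda^4\sqrt{V_\rho}/\rho.
\end{equation}
So, for $\rho_1\leq\rho\leq\rho_*$,
\[
V_\rho^{-1/2}\geq V_{\rho_1}^{-1/2}-C\Lambda^4\log(r/\rho_1)\geq c(\log r)^{1/4}-C\Lambda^4\log\log r.
\]
This proves the claim, since $r$ is large.
\smallskip

{\em Step 2: $\rho_*>c_0r$.}
Suppose not, so that $\chi_{\rho_*}=\Lambda\rho_*^\alpha$. Define $t$ by $tU(t)=\chi_{\rho_*}$, that is, $r(t)=\Lambda^{1/\alpha}\rho_*$. By choosing $c_0$ small in terms of $\Lambda$, we make $t/m$ as small as we wish. We have $t=\chi_{\rho_*}^2(\log et)^{-1/2}$ and $\rho_*>\rho_1$, so Step~1 gives $\chi^{(2)}_{\rho_*}\leq T\chi_{\rho_*}$ with $T=Ct\leq m$. Therefore
\[
T\psi_{\beta,\rho_*}(T)\geq\chi_{\rho_*}-\chi^{(2)}_{\rho_*}/(4T)\geq tU(t)/2.
\]
Lemma~\ref{lem:cutoff}(ii) provides $m'\leq m$ with $m'\asymp t$ and $p:=\pi_{\beta,\rho_*}(m')\geq cU(t)$. By~\eqref{eq:q}, $p\rho_*^d/m'\geq c\Lambda^{-3}\log(et)\geq D$, since $t$ is large when $r$ is. Also $sp\geq D\rho_*^\alpha$ for $s=Ct/\Lambda$. Lemma~\ref{lem:hit}, with $\beta'=\beta$ and $\rho'=\infty$, now gives
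\[
c\Lambda^{1/4}U(t)\leq\pi_{\beta_c}(s)\leq\pi_\beta(s)\leq2\pi_\beta(m')\leq CU(t).
\]
This is false for large $\Lambda$. We fix such a $\Lambda$, and conclude that $\chi_\rho\asymp\rho^\alpha$ for $\rho\leq c_0r$.
\smallskip

{\em Step 3: exponential moments.}
Let $\mathbf{e}$ be a coordinate vector, and set
\[
\chi_\rho[\lambda]=\sum_xe^{\lambda x\cdot\mathbf{e}}\tau_\rho(x)=\sum_x\cosh(\lambda x\cdot\mathbf{e})\tau_\rho(x),\qquad
\Delta_\rho[\lambda]=\frac1{\chi_\rho}-\frac1{\chi_\rho[\lambda]}.
\]
It suffices to find $\kappa>0$ such that
\begin{equation}\label{eq:expmoment}
\chi_\rho[\kappa/\rho]\leq2\chi_\rho\qquad\text{for }1\leq\rho\leq c_0r.
\end{equation}
Let $A>1$, $\rho'=A\rho\leq c_0r$ and $\sigma=\beta(\varphi(\rho)-\varphi(\rho'))\leq C\rho^{-\alpha}$. Cutting a path at its $\rho$-long edges and using the BK inequality gives $\chi_{\rho'}[\lambda]\leq\sum_{k\geq0}\chi_\rho[\lambda]^{k+1}(\sigma\cosh\lambda\rho')^k$. This and the integrated form of~\eqref{eq:flow} yield
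\[
\frac1{\chi_{\rho'}[\lambda]}\geq\frac1{\chi_\rho[\lambda]}-\sigma\cosh\lambda\rho',\qquad\qquad
\frac1{\chi_{\rho'}}\leq\frac1{\chi_\rho}-\sigma\big(1-C(\log e\rho)^{-1/4}\big).
\]
Assume~\eqref{eq:expmoment} at $\rho$ with $\kappa\leq1$, and take $\lambda=\kappa/\rho'$. Since $\cosh(u/A)-1\leq A^{-2}(\cosh u-1)$, we have $\Delta_\rho[\lambda]\leq A^{-2}/\chi_\rho$. Subtracting the two inequalities above gives
\[
\chi_{\rho'}\Delta_{\rho'}[\lambda]\leq CA^\alpha\big(A^{-2}+\kappa^2+(\log e\rho)^{-1/4}\big).
\]
As $\alpha<2$, we can choose $A$, and then $\kappa$ and $\rho_0$, so that the right side is at most $1/2$ for $\rho\geq\rho_0$. This is~\eqref{eq:expmoment} at $\rho'$.

To start the induction, let $\rho\leq A\rho_0$. Then $\chi_\rho$ is bounded, so $|\comp_0|$ has a uniform exponential tail by~\eqref{eq:classical}. The diameter of $\comp_0$ is at most $\rho|\comp_0|$, so~\eqref{eq:expmoment} holds for these $\rho$ after decreasing $\kappa$.
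\end{proof}

\section{Coalescence of Prim's algorithm}\label{sec:prim}

In this section we prove Theorem~\ref{thm:main}. We fix $b>\beta_c$ and an integer $L\geq2$, and write $t_i=L^i$. Constants may now depend on $b$ and $L$.

\subsection{The weights chosen by the algorithm}

\begin{proposition}[Confinement implies low weights]\label{prop:weights}
There is $K_0$ such that the following holds. Let $t\geq1$ be an integer, $K\geq K_0$, and let $\beta\leq b$ satisfy $\pi_\beta(t)\geq KU(t)$. Then, for all $R\geq1$,
\[
\prob\Big(\max_{t\leq s<Lt}w_s>\beta,\ |\prim_t\cap B_R|\geq t/2\Big)\leq C\big(1+R/r(t)\big)^d\exp(-cK^{1/4}).
\]
\end{proposition}

\begin{proof}
By decreasing $\beta$ we may assume that $\pi_\beta(t)=KU(t)$. For large $K_0$ this forces $\beta>\beta_c$. Define $\rho$ by $\rho^\alpha=K^{1/2}r(t)^\alpha$, and set
\[
H=\{y\colon|\comp_y(\beta,\rho)|\geq Lt\},\qquad p=\pi_{\beta,\rho}(Lt).
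\]
By Corollary~\ref{cor:window}, $1+\beta\varphi(\rho)t\psi_\beta(t)\leq CK^{1/2}$. Let $t'=t/(CK^{1/2})$. We have $t'\geq1$, since $K\leq1/U(t)\leq t^{1/2}$ and $K$ is large. Lemma~\ref{lem:cutoff}(i) and Proposition~\ref{prop:persist} give
\[
KU(t)\leq\psi_\beta(t)\leq\psi_{\beta,\rho}(t')\leq CK^{1/4}\big(p+U(t)\big).
\]
Hence $p\geq cK^{3/4}U(t)$. By~\eqref{eq:q}, this implies $p\rho^d/t\geq cK^{3/4}$ and $tp\rho^{-\alpha}\geq cK^{1/4}$.

Cover $B_R$ by at most $C(1+R/r(t))^d$ lattice cubes of diameter at most $\rho$ and volume at least $c\rho^d$. By Lemma~\ref{lem:conc}, every cube contains at least $cp\rho^d$ points of $H$, except on an event whose probability is bounded as in the statement.

Condition on the $\rho$-short edges, which determine $H$, and assume that this exception does not occur. Run the algorithm, revealing the $\rho$-long edges at $v_s$ at step $s$. Call step $s$ a {\em success} if $v_s$ lies in $H$ or is joined to $H$ by an edge of weight at most $\beta$. Suppose that there has been no success before step $s$ and that $v_s\in B_R\setminus H$. Then the $\rho$-long edges from $v_s$ to $H$ are unrevealed, so by~\eqref{eq:ratelow} step $s$ fails with conditional probability at most $\exp(-cp\rho^{-\alpha})$. The probability of visiting $B_R$ at least $t/2$ times without a success is therefore at most $\exp(-cK^{1/4})$. Finally, by~\eqref{eq:basic}, a success in the first $t$ steps gives $w_s\leq\beta$ for $t\leq s<Lt$.
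\end{proof}

\subsection{Confinement in space}

Throughout this subsection we are in case (a) of Theorem~\ref{thm:main}. A vertex $v$ of $\prim_n(x)$ is {\em $R$-local} if $|v-x|\leq R$ and the path from $x$ to $v$ in $\prim_n(x)$ has only $R$-short edges. The tree $\prim_n(x)$ is {\em $R$-confined} if at least $n/2$ of its vertices are $R$-local.

\begin{proposition}[Low weights imply confinement]\label{prop:confine}
Let $L$ be large enough in terms of $b$. Let $j\geq0$, $n=t_j$ and $K\geq1$. For $i<j$, put $K_i=KL^{(j-i)/100}$, and let $\beta_i\in[\beta_c,b]$ satisfy $\pi_{\beta_i}(t_i)\leq K_iU(t_i)$. Define
\[
E_j=\big\{w_s\leq\beta_i\text{ whenever }t_i\leq s<t_{i+1}\text{ and }i<j\big\}.
\]
Then, for all $R\geq r(n)$,
\[
\prob\big(E_j\cap\{\prim_n\text{ is not $R$-confined}\}\big)\leq CK^9\big(r(n)/R\big)^{1/3}.
\]
\end{proposition}

\begin{proof}
Let $\bar\beta_i=\max_{i\leq k<j}\beta_k$ and $u_i=K_iU(t_i)$. The sequence $u_i$ decreases and $t_iK_i^{-2/a}$ increases. So Corollary~\ref{cor:window} shows that $\psi_{\bar\beta_i}(n)\leq Cu_i$ and that $\bar\beta_i$ is critical up to volume $t_iK_i^{-2/a}$.

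Say that $v_s$ has {\em stage} $i$ if $t_i\leq s<t_{i+1}$. Let $\cT\subseteq\prim_n$ be obtained by stopping the algorithm just before the first step that violates $E_j$, so that $\cT=\prim_n$ on $E_j$. All edges of $\cT$ that descend from a vertex of stage $i$ have weight at most $\bar\beta_i$.

An {\em offer} of $v_s$ is an edge of weight at most $b$ from $v_s$ to a vertex outside $\prim_s$. Given $\cG_{s-1}$, the offers of $v_s$ are Poisson with the original intensity. For an offer $e$, let $N_e$ be the number of vertices of $\cT$ whose path from $0$ uses $e$. If $v_s$ has stage $i$, these vertices lie in the cluster of the outer end of $e$ in $\omega(\bar\beta_i)$ with $\prim_s$ deleted. Thus
\begin{equation}\label{eq:offer}
\expec[N_e\mid\cG_s]\leq n\psi_{\bar\beta_i}(n)\leq Cnu_i.
\end{equation}

{\em The case $\alpha<1$.}
For $v\in\cT$, let $Y(v)$ be the sum of $\ell(e)\wedge R$ along the path from $0$ to $v$. If $Y(v)<R$, then $v$ is $R$-local. The sum of $\ell(e)\wedge R$ over the offers of one vertex has conditional mean at most $b\big(\varphi(1)+\int_1^R\varphi\big)\leq CR^{1-\alpha}$. By~\eqref{eq:offer} and~\eqref{eq:regular},
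\[
\expec\sum_{v\in\cT}Y(v)\leq CnR^{1-\alpha}\sum_{i<j}t_iu_i\leq CnR^{1-\alpha}Kr(n)^\alpha.
\]
On the event in the statement the sum on the left is at least $nR/2$. Markov's inequality gives the bound $CK(r(n)/R)^\alpha$, which suffices since $\alpha\geq1/3$.
\smallskip

{\em The case $1\leq\alpha=d/3<2$.}
Here $a=1/4$. Put $\rho_i=1\vee c_0K_i^{-8/\alpha}r(t_i)$. By Proposition~\ref{prop:length}, and trivially when $\rho_i=1$,
\begin{equation}\label{eq:segment}
\sum_x(1+|x|/\rho_i)\tau_{\bar\beta_i,\rho_i}(x)\leq C\rho_i^\alpha,
\end{equation}
with $C$ independent of $L$. By~\eqref{eq:regular}, $(\rho_{i+1}/\rho_i)^\alpha\leq L^{8/100+3/4}\leq L^{7/8}$.

We cut $\cT$ into subtrees called {\em segments}, each of which has a {\em type}. The root starts a segment of type $0$. Let $x$ belong to a segment of type $i$. A child attached to $x$ by a $\rho_i$-short edge belongs to the same segment. A child attached by a $\rho_i$-long edge starts a new segment, whose type is the stage of $x$. The stage of a vertex is thus at least the type of its segment. Let $o(x)$ be the first vertex of the segment of $x$, and set
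\[
A_k=\expec\sum_{x\text{ in a segment of type }k}\big(1+|x-o(x)|/\rho_k\big).
\]

A segment of type $k$ that starts at an offer of $v_s$ lies in a cluster of $\omega(\bar\beta_k,\rho_k)$ with $\prim_s$ deleted. By~\eqref{eq:segment}, its contribution to $A_k$ has conditional mean at most $C\rho_k^\alpha$ given $\cG_s$. The offers that can start such a segment are the $\rho_i$-long offers of vertices of stage $k$ in segments of type $i\leq k$. There are at most $t_{k+1}$ such vertices with $i=k$, and on average at most $A_i$ for each $i<k$. Hence
\[
A_k\rho_k^{-\alpha}\leq C_2\Big(t_{k+1}\rho_k^{-\alpha}+\sum_{i<k}A_i\rho_i^{-\alpha}\Big),
\]
where $C_2$ does not depend on $L$. The segment of the root is a single vertex, as $\rho_0=1$, and is absorbed in the first term. That term grows by a factor of at least $L^{1/8}$ from $k$ to $k+1$. If $2C_2\sum_{l\geq1}L^{-l/8}\leq1$, induction gives $A_k\leq2C_2t_{k+1}$.

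For $v\in\cT$, define $Y(v)$ by following the path from $0$ to $v$. Add $\ell(e)^{1/2}$ for each edge $e$ between two segments, and add $|x-o(x)|^{1/2}$ for the last vertex $x$ of the path in each segment. If $Y(v)\leq R^{1/2}$, then $v$ is $R$-local, because the square root is subadditive and $\rho_i\leq R$.

A vertex $x=v_s$ in a segment of type $i$ contributes to $\sum_vY(v)$ the amount
\[
|x-o(x)|^{1/2}+\sum_{e}\big(|x-o(x)|^{1/2}+\ell(e)^{1/2}\big)N_e,
\]
where $e$ runs over the $\rho_i$-long offers of $x$. By~\eqref{eq:rates} and~\eqref{eq:offer}, its mean given $\cG_{s-1}$ is at most $C\rho_i^{1/2}(1+|x-o(x)|/\rho_i)(1+nu_i\rho_i^{-\alpha})$. Since $t_iu_i\rho_i^{-\alpha}\leq CK_i^9$, we obtain
\[
\expec\sum_{v\in\cT}Y(v)\leq C\sum_{i<j}t_i\rho_i^{1/2}\big(1+nu_i\rho_i^{-\alpha}\big)\leq Cn\sum_{i<j}K_i^9r(t_i)^{1/2}\leq CnK^9r(n)^{1/2}.
\]
The last step uses that $r(t_i)^{1/2}$ grows by a factor of at least $L^{1/8}>L^{9/100}$ at each stage. Markov's inequality gives the bound $CK^9(r(n)/R)^{1/2}$.
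\end{proof}

We now feed the last two propositions into each other:

\begin{corollary}[Confinement of Prim's algorithm]\label{cor:confine}
In case (a) of Theorem~\ref{thm:main}, for every $\delta>0$ there are $L$ and $M$ such that
\[
\prob\big(\prim_n\text{ is $Mr(n)$-confined}\big)\geq1-\delta\qquad\text{for all }n\in\{1,L,L^2,\ldots\}.
\]
\end{corollary}

\begin{proof}
Choose $b$ with $\prob(\sup_sw_s>b)\leq\delta/2$, then $L$ as in Proposition~\ref{prop:confine}, and then $K$ large. Let $n=t_N$ and $K_i=KL^{(N-i)/100}$. For $i<N$, let $\beta_i$ be the largest $\beta\in[\beta_c,b]$ with $\pi_\beta(t_i)\leq K_iU(t_i)$. For every $j\leq N$, Proposition~\ref{prop:confine} with $K_j$ in place of $K$ gives
\begin{equation}\label{eq:induct}
\prob\big(E_j\cap\{\prim_{t_j}\text{ is not $K_j^{30}r(t_j)$-confined}\}\big)\leq C/K_j.
\end{equation}
Let $j<N$. If $\beta_j=b$, then $E_j\setminus E_{j+1}\subseteq\{\sup_sw_s>b\}$. Otherwise $\pi_{\beta_j}(t_j)=K_jU(t_j)$, and~\eqref{eq:induct} and Proposition~\ref{prop:weights} give
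\[
\prob(E_j\setminus E_{j+1})\leq C/K_j+CK_j^{30d}\exp(-cK_j^{1/4})\leq C/K_j.
\]
Since $E_0$ always holds, $\prob(E_N^c)\leq\delta/2+C/K$. We conclude by~\eqref{eq:induct} with $j=N$, taking $M=K^{30}$.
\end{proof}

\subsection{Coalescence at and below the critical dimension}

To use different scales independently, we need to identify many vertices of $\prim_\infty(x)$ from the short edges alone. For $R>1$ the $R$-short edges connect $\Z^d$. We call Prim's algorithm on this graph the {\em $R$-short run}.

\begin{lemma}[Comparison with the short run]\label{lem:short}
If $\prim_n(x)$ is $R$-confined, then the $R$-short run from $x$ visits at least $\lceil n/2\rceil$ vertices of $x+B_R$, and the first $\lceil n/2\rceil$ of them belong to $\prim_\infty(x)$.
\end{lemma}

\begin{proof}
Let $y_1,y_2,\ldots$ be the vertices of the $R$-short run. Let $I$ be the longest initial part of this sequence that is contained in $\prim_\infty(x)$. It suffices to show that $I$ contains every $R$-local vertex. Arguing along tree paths, we need only show the following: if $y_i\in I$ has a child $v$ in $\prim_\infty(x)$, attached by an $R$-short edge $e$, then $v\in I$. We may assume that $v\notin\{y_1,\ldots,y_i\}$.

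Let $Q$ be the cluster of $y_i$ formed by all edges lighter than $e$. When the full algorithm adds $e$, no lighter edge leaves its current tree. So $Q$ is finite, is contained in $\prim_\infty(x)$, and does not contain $v$.

Let $h\leq i$ be the last index such that the short run adds $y_h$ by an edge heavier than $e$, with $h=1$ if there is none. No $R$-short edge lighter than $e$ leaves $\{y_1,\ldots,y_{h-1}\}$. So $y_h,\ldots,y_i$ lie in $Q$, and so do the following vertices for as long as the short run uses edges lighter than $e$. This must stop, since $Q$ is finite. At that moment $e$ is available, so it is the next edge used. Hence $v\in I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Fix $z\in\Z^d$ and $\delta\in(0,1)$, and take $L$ and $M$ from Corollary~\ref{cor:confine}. Let $n_k=L^{lk}$ and $R_k=Mr(n_k)$ for $k\geq1$. We choose the integer $l$ so large that $n_1\geq4$, $R_1>|z|\vee1$ and $R_{k+1}\geq6R_k$ for all $k$.

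Consider the $R_k$-short runs from $0$ and from $z$, and the first $\lceil n_k/2\rceil$ vertices that they visit in $B_{R_k}$ and $z+B_{R_k}$, respectively. By a fixed rule, select from these two sets disjoint subsets $S_k$ and $S_k'$, each of size $\lfloor n_k/4\rfloor$. If one of the runs visits too few such vertices, take instead fixed disjoint subsets of $B_{R_k}$ of that size; these exist because Corollary~\ref{cor:confine} forces $|B_{R_k}|\geq n_k/2$. The sets $S_k$ and $S_k'$ depend only on the $R_k$-short edges. By Corollary~\ref{cor:confine} and Lemma~\ref{lem:short}, the event
\[
\Omega_k=\big\{S_k\subseteq\prim_\infty(0),\ S_k'\subseteq\prim_\infty(z)\big\}
\]
has probability at least $1-2\delta$.

Let $X_k$ count the edges between $S_k$ and $S_k'$ with weight at most $\beta_c/2$ and range in $(3R_k,6R_k]$. All pairs involved are at distance at most $3R_k$. So, given the $R_k$-short edges, $X_k$ is Poisson with the deterministic mean
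\[
\mu_k=\lfloor n_k/4\rfloor^2\,\frac{\beta_c}2\,\big(J(3R_k)-J(6R_k)\big)\geq c\,q(n_k)\geq\frac ck,
\]
where $c$ does not depend on $k$. Also, $X_k$ is determined by the $R_{k+1}$-short edges. The variables $X_k$ are therefore independent, and $\sum_k\mu_k=\infty$.

Take a configuration in $\Omega_k$ and insert one extra edge $e$ of the kind counted by $X_k$. The run from $0$ is unchanged until it first visits an end of $e$, so it does visit one. It then also visits the other. Indeed, otherwise all its later weights would be at most $\beta_c/2$, which is impossible as the clusters of $\omega(\beta_c/2)$ are finite. The same applies to the run from $z$. Hence $0\sim z$ after the insertion. By the Mecke formula~\cite[Theorem~4.1]{LP},
\[
\expec\big[X_k;\,0\not\sim z\big]\leq\mu_k\prob(\Omega_k^c)\leq2\delta\mu_k.
\]
Let $X=X_1+\cdots+X_N$, which is Poisson with mean $\mu=\mu_1+\cdots+\mu_N$. Then
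\[
\mu\,\prob(0\not\sim z)\leq\expec\big[X;\,0\not\sim z\big]+\expec|X-\mu|\leq2\delta\mu+\sqrt\mu.
\]
Letting $N\to\infty$ and then $\delta\to0$ gives $\prob(0\not\sim z)=0$. Since $z$ was arbitrary, $\MSF$ is almost surely connected.
\end{proof}

\subsection{Disjoint runs above the critical dimension}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Since $d>3\alpha$, there is $\eta>0$ with $(\frac12-\eta)\frac{d+\alpha}\alpha>2+2\eta$. For large $k$, put
\[
\beta_k=\beta_c+t_k^{-1/2+\eta},\qquad\rho_k^\alpha=c_3t_k^{1/2-\eta},\qquad\omega_k=\omega(\beta_k,\rho_k).
\]
If $c_3$ is small, then Theorem~\ref{thm:input} and~\eqref{eq:diff} give $\chi_{\beta_k,\rho_k}\leq C\rho_k^\alpha$. Here $c_3$ and $C$ do not depend on $L$, which we choose below.
\smallskip

{\em Step 1: the weights.}
By~\eqref{eq:classical}, $\pi_{\beta_k}(t_k)\geq ct_k^\eta U(t_k)$. Take $t=t_k$ and $R=t^{1+2/\alpha}$. If $\prim_t\not\subseteq B_R$, then $\prim_t$ contains an $(R/t)$-long edge. Thus
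\[
\prob\big(\prim_t\not\subseteq B_R,\ \sup\nolimits_sw_s\leq b\big)\leq tb\varphi(R/t)\leq C/t.
\]
Apply Proposition~\ref{prop:weights} and the Borel--Cantelli lemma, and then let $b\to\infty$. Almost surely, for all large $k$,
\begin{equation}\label{eq:highlevel}
w_s\leq\beta_k\qquad\text{for }t_k\leq s<t_{k+1}.
\end{equation}
Given $\delta>0$, fix $k_0$ such that~\eqref{eq:highlevel} holds for all $k>k_0$ with probability at least $1-\delta$. From now on, we halt each run just before its first step that violates~\eqref{eq:highlevel} for some $k>k_0$.
\smallskip

{\em Step 2: sets that cover a run.}
For a root $x$, we build increasing finite sets $\cA_k=\cA_k(x)$, where $\cA_k$ is a union of clusters of $\omega_k$. Let $\cA_{k_0}$ be the union of the $\omega_{k_0}$-clusters of the vertices of $\prim_{t_{k_0+1}}(x)$ and of their neighbours in $\omega(\beta_{k_0})$. Its expected size is finite. For $k>k_0$, round $k$ turns $\cA_{k-1}$ into $\cA_k$ as follows.
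\begin{itemize}
\item[$\rhd$] Reveal the edges of $\omega_k$ that leave $\cA_{k-1}$, all of which are $\rho_{k-1}$-long. Add the $\omega_k$-clusters of their outer ends.
\item[$\rhd$] For $s=t_k,\ldots,t_{k+1}-1$ in turn, unless the run has halted, find $v_{s+1}$. Reveal its $\rho_k$-long edges of weight at most $\beta_k$, and add the $\omega_k$-clusters of their ends.
\end{itemize}
At each step, all edges of weight at most $\beta_k$ that touch $\prim_s(x)$ are known and have both ends in the current set. So we know whether the run halts, and if it does not, then $v_{s+1}$ is known and already lies in the set. Hence $\bigcup_k\cA_k(x)$ contains the run.

Everything revealed concerns edges that touch the current set. Each edge leading out of it therefore adds at most $C\rho_k^\alpha$ vertices on average. By~\eqref{eq:rates},
\[
\expec|\cA_k|\leq C_3L^{1/2}\,\expec|\cA_{k-1}|+C_3t_{k+1},
\]
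with $C_3$ independent of $L$. Taking $L\geq4C_3^2$ gives $\expec|\cA_k|\leq Ct_k$, where $C$ may now depend on $k_0$.
\smallskip

{\em Step 3: two roots.}
Suppose that $\cA_{k-1}(0)$ and $\cA_{k-1}(z)$ are disjoint. Perform round $k$ for $0$ and then for $z$, exploring clusters one vertex at a time. Stop if the two sets meet, or if one of them has more than $t_k^{1+\eta}$ vertices. The latter has probability at most $Ct_k^{-\eta}$.

While one set grows, the other is a union of clusters of $\omega(\beta_k,\rho_{k-1})$. So it can only be entered by a $\rho_{k-1}$-long edge of weight at most $\beta_k$. No such edge between the two sets has been found earlier, since each one found has both ends in the set that found it. Each of the two rounds examines at most $t_k^{2+2\eta}$ pairs between the sets. By~\eqref{eq:rates}, the probability that the sets first meet in round $k$ is at most
\[
Ct_k^{-\eta}+Ct_k^{2+2\eta}\rho_{k-1}^{-d-\alpha}.
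\]
This bound does not depend on $z$, and it is summable by the choice of $\eta$. For each fixed $k$, the sets $\cA_k(0)$ and $\cA_k(z)-z$ are finite and have the same law. So $\cA_k(0)$ and $\cA_k(z)$ are disjoint with probability tending to $1$ as $|z|\to\infty$.

If neither run halts and the sets never meet, then $0\not\sim z$. Thus $\limsup_{|z|\to\infty}\prob(0\sim z)\leq2\delta$, and $\delta$ was arbitrary. Finally, for each $m$, any $m$ vertices that are far enough apart lie in distinct trees with probability close to $1$. So there are almost surely infinitely many trees.
\end{proof}

\section{Examples and remaining cases}\label{sec:examples}

\subsection{Example kernels}

\paragraph{\bf The line}
For $d=1$, Theorem~\ref{thm:main} covers all $0<\alpha<1$, which is the whole range in which the model has a continuous phase transition. The forest has infinitely many trees for $\alpha<1/3$, and is a single tree for $1/3\leq\alpha<1$.
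\medskip

\paragraph{\bf The cubic lattice with sparse long edges}
Let $d=3$ and $\varepsilon>0$, and give the pair $\{x,y\}$ the rate $\ind_{\{|x-y|=1\}}+\varepsilon|x-y|^{-3-\alpha}$. Assumption~\ref{ass:kernel} holds after interpolating on $[1,\sqrt2]$. For $\alpha=1$ the forest is a single tree, however small $\varepsilon$ is. For every $\alpha<1$ it has infinitely many trees. The same happens in $\Z^4$ and $\Z^5$, with thresholds $\alpha=4/3$ and $\alpha=5/3$.

\subsection{A discussion on the assumptions}

We expect the forest to be connected whenever $d\leq5$ and $\alpha\geq d/3$. Theorem~\ref{thm:main} does not cover $\alpha>d/3$ with $\alpha\geq1$. For $d\geq2$ in that range, the volume tail in~\cite{H2} is only established under a condition on the correlation length, and we have no analogue of Proposition~\ref{prop:length}. Finite-range models need a further idea. Long edges are what allows us to join two large sets in the same ball without knowing their shapes, and we use this both in Lemma~\ref{lem:hit} and in the final coalescence step.

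\appendix
\section{List of symbols and notation}\label{app:symbols}

\noindent
\begin{tabular}{ll}
$\prim_n(x)$, $\MSF$ & Prim's tree with $n$ vertices from $x$; the minimal spanning forest\\
$v_s$, $w_s$ & The $s$-th vertex of a run; the weight of the edge that adds $v_{s+1}$\\
$\ell(e)$, $\varphi(\rho)$ & Range of an edge; rate of $\rho$-long edges at a vertex\\
$\omega(\beta,\rho)$, $\comp_x$ & Edges of weight at most $\beta$ and range at most $\rho$; the cluster of $x$\\
$\pi$, $\psi$ & Tail and normalised truncated mean of the cluster volume\\
$\tau$, $\chi^{(p)}$ & Two-point function; $p$-th moment of the cluster volume\\
$U(t)$, $r(t)$ & Order of the critical tail; length scale of volume $t$\\
$q(t)$ & The coalescence rate $t^2r(t)^{-d-\alpha}$
\end{tabular}

\begin{thebibliography}{99}

\bibitem{AN} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. {\em J. Stat. Phys.}, 36:107--143, 1984.

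\bibitem{AS} D.~Aldous and J.~M. Steele. The objective method: probabilistic combinatorial optimization and local weak convergence. In {\em Probability on Discrete Structures}, pages 1--72. Springer, 2004.

\bibitem{AM} K.~S. Alexander and S.~A. Molchanov. Percolation of level sets for two-dimensional random fields with lattice symmetry. {\em J. Stat. Phys.}, 77:627--643, 1994.

\bibitem{BGP} T.~Bai, C.~Gu, and Y.~Peres. The minimal spanning forest is disconnected in high dimensions. arXiv:2612.09960, 2026.

\bibitem{Berger} N.~Berger. Transience, recurrence and critical behavior for long-range percolation. {\em Comm. Math. Phys.}, 226:531--558, 2002.

\bibitem{CCN} J.~T. Chayes, L.~Chayes, and C.~M. Newman. The stochastic geometry of invasion percolation. {\em Comm. Math. Phys.}, 101:383--407, 1985.

\bibitem{CGH} B.~Corsini, R.~G\"undlach, and R.~van der Hofstad. Local limit of Prim's algorithm. arXiv:2507.04867, 2025.

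\bibitem{DCT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. {\em Comm. Math. Phys.}, 343:725--745, 2016.

\bibitem{GG} S.~Ghosh and L.~Goldstein. Concentration of measures via size-biased couplings. {\em Probab. Theory Related Fields}, 149:271--278, 2011.

\bibitem{Grimmett} G.~Grimmett. {\em Percolation}. Springer, second edition, 1999.

\bibitem{H1} T.~Hutchcroft. Critical long-range percolation I: High effective dimension. arXiv:2508.18807, 2025.

\bibitem{H2} T.~Hutchcroft. Critical long-range percolation II: Low effective dimension. arXiv:2508.18808, 2025.

\bibitem{H3} T.~Hutchcroft. Critical long-range percolation III: The upper critical dimension. arXiv:2508.18809, 2025.

\bibitem{JR} T.~S. Jackson and N.~Read. Theory of minimum spanning trees. I. Mean-field theory and strongly disordered spin-glass model. {\em Phys. Rev. E}, 81:021130, 2010.

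\bibitem{Janson} S.~Janson. Poisson approximation for large deviations. {\em Random Structures Algorithms}, 1:221--229, 1990.

\bibitem{LP} G.~Last and M.~Penrose. {\em Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{LPS} R.~Lyons, Y.~Peres, and O.~Schramm. Minimal spanning forests. {\em Ann. Probab.}, 34:1665--1692, 2006.

\bibitem{NSch} C.~M. Newman and L.~S. Schulman. One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\leq2$. {\em Comm. Math. Phys.}, 104:547--571, 1986.

\bibitem{NS94} C.~M. Newman and D.~L. Stein. Spin-glass model with dimension-dependent ground state multiplicity. {\em Phys. Rev. Lett.}, 72:2286--2289, 1994.

\bibitem{NS96} C.~M. Newman and D.~L. Stein. Ground-state structure in a highly disordered spin-glass model. {\em J. Stat. Phys.}, 82:1113--1132, 1996.

\bibitem{NTW} C.~M. Newman, V.~Tassion, and W.~Wu. Critical percolation and the minimal spanning tree in slabs. {\em Comm. Pure Appl. Math.}, 70:2084--2120, 2017.

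\bibitem{Pem} R.~Pemantle. Choosing a spanning tree for the integer lattice uniformly. {\em Ann. Probab.}, 19:1559--1574, 1991.

\bibitem{Prim} R.~C. Prim. Shortest connection networks and some generalizations. {\em Bell System Tech. J.}, 36:1389--1401, 1957.

\end{thebibliography}

\end{document}
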